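\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfh}{\mathbf{h}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfu}{\mathbf{u}}
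\newcommand{\bfv}{\mathbf{v}}
\newcommand{\bfz}{\mathbf{z}}
\newcommand{\bfom}{\boldsymbol{\omega}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\frakM}{\mathfrak{M}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calP}{\mathcal{P}}

\begin{document}

\title{Large prime factors of norm forms in dense variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that when $A$ and $B$ are subsets of $\{1,\dots,N\}$ of positive density and $N$ is large, some sum $a^2+b^2$ with $a \in A$, $b \in B$ has a prime factor of size at least $c|A||B|$, for an absolute constant $c>0$. This is optimal up to the value of $c$, and we prove the corresponding optimal bound for norm forms of every degree. The proof rests on an asymptotic formula for the prime values of a norm form on a product of arbitrary dense sets, and on a sharp inequality for the associated local problem.
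\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

This article is concerned with the prime factors of a polynomial whose variables are confined to sets about which nothing is known except their size. The polynomials that we consider are norm forms. We fix a number field $K$ of degree $n \geq 2$, with ring of integers $\OK$, and a basis $\bfom=(\omega_1,\dots,\omega_n)$ of $K$ over $\Q$ consisting of elements of $\OK$. We put
\begin{align*}
\Phi(\bfa) = \Nm_{K/\Q}(\bfa\cdot\bfom),
\qquad
\bfa\cdot\bfom = a_1\omega_1+\dotsb+a_n\omega_n .
\end{align*}
Examples are $a^2+b^2$ and $a^3+2b^3+4c^3-6abc$, and every irreducible binary quadratic form is of this shape up to a constant factor. Given subsets $A_1,\dots,A_n$ of $[N]=\{1,\dots,N\}$, we ask how large the greatest prime factor $P^+(\Phi(\bfa))$ must become as $\bfa$ ranges over $A_1\times\dotsb\times A_n$.

For the linear polynomial $a+b$ this question was studied by Balog and S\'ark\"ozy~\cite{BS}, and S\'ark\"ozy and Stewart~\cite{SS:Sums} proved that two sets of density $\delta$ always contain elements with $P^+(a+b) \geq c(\delta)N$. Polynomials of higher degree are much harder to handle, since one then looks for prime factors far larger than the variables. S\'ark\"ozy and Stewart~\cite{SS:Products} conjectured that dense sets always yield $P^+(ab+1)\geq c(\delta)N^2$; see Matom\"aki~\cite{Matomaki} for a partial result. We answer the same question for $a^2+b^2$, where to our knowledge not even the bound $N^{2-\eps}$ was known, and we also determine the dependence on the density.

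\begin{theorem}[Prime factors of sums of two squares]
\label{thm:squares}
There is an absolute constant $c>0$ with the following property. Let $\delta\in(0,1]$ and $N \geq N_0(\delta)$, and suppose that $A,B\subset[N]$ satisfy $|A||B|\geq\delta N^2$. Then there exist $a\in A$ and $b\in B$ such that
\begin{align*}
P^+(a^2+b^2)\geq c\,|A||B|.
\end{align*}
\end{theorem}

The order $|A||B|$ cannot be improved, as one sees by taking $A=B$ to be an initial interval, or the set of multiples of a fixed integer. The second example also shows that $a^2+b^2$ need never be prime.

Theorem~\ref{thm:squares} is closely tied to the study of Gaussian primes with restricted coordinates. Fouvry and Iwaniec~\cite{FI} counted the primes $a^2+b^2$ with $a$ unrestricted and $b$ in an arbitrary set of density at least a negative power of $\log N$, and Merikoski~\cite{Merikoski} has treated sets of size $N^{1-c}$. Green and Sawhney~\cite{GS} were able to restrict both variables to the primes, for forms such as $a^2+4b^2$, and Achenjang and Woo~\cite{AW} extended their method to several linear forms together with a quadratic form. These last two works estimate sums such as $\sum f(a)g(b)\Lambda(a^2+4b^2)$ when a Gowers norm of $f$ is smaller than a large negative power of $\log N$. This suffices for the primes, whose structured part is explicit. An arbitrary dense set, on the other hand, may correlate with polynomial phases and nilsequences of any kind.

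Our main analytic result says that none of this structure matters, in any degree: the number of prime values depends only on how the sets are distributed in residue classes to small moduli. To state it, let $W(z)=\prod_{p<z}p$, and call an ideal of $\OK$ \emph{$z$-rough} when it is coprime to $W(z)$. Let $\kappa$ be the residue at $1$ of the Dedekind zeta function of $K$, and put
\begin{align*}
V(z)=\prod_{\fp \mid W(z)}\Big(1-\frac{1}{\Nm\fp}\Big).
\end{align*}
Given a nonzero ideal $\fk\subset\OK$, which plays the role of a cofactor, we define for $x\in\fk$ and $z \geq 3$
\begin{align*}
\Lambda^{\fk}(x)=\Lambda_K(x\fk^{-1}),
\qquad
\Lambda^{\fk}_z(x)=\frac{1[\,x\fk^{-1}\text{ is $z$-rough}\,]}{\kappa V(z)},
\end{align*}
where $\Lambda_K$ is the von Mangoldt function on ideals. Both functions vanish at $0$, and we extend them by zero to $\OK$. Note that the second one is periodic.

\begin{theorem}[Prime values of norm forms in dense variables]
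\label{thm:asympt}
There exists $w_0=w_0(\bfom)$ such that the following holds. Fix a nonzero ideal $\fk\subset\OK$ and a number $w\geq w_0$ exceeding every prime factor of $\Nm\fk$. As $N\to\infty$, we have
\begin{align*}
\sum_{\bfa\in[N]^n}\big(\Lambda^{\fk}-\Lambda^{\fk}_w\big)(\bfa\cdot\bfom)\, f_1(a_1)\cdots f_n(a_n)
= O(w^{-1/4}N^n)+o(N^n),
\end{align*}
uniformly for functions $f_1,\dots,f_n:[N]\to[-1,1]$. The constant in the first error term depends only on $\bfom$.
\end{theorem}

Say that $A\subset\N$ is \emph{equidistributed with density $\alpha$} when its intersection with every residue class modulo every $q$ has natural density $\alpha/q$. Examples are the sets defined by $P^+(a)\leq a^\eps$, by a prescribed value of the Liouville function, or by $\{a^2\sqrt2\}<1/2$.

\begin{corollary}
\label{cor:equid}
There is a constant $\frakS=\frakS(\Phi)$, positive unless some prime divides all the values of $\Phi$, with the following property. If $A_1,\dots,A_n\subset\N$ are equidistributed with densities $\alpha_1,\dots,\alpha_n$, then the number of $\bfa\in\prod_i(A_i\cap[N])$ with $|\Phi(\bfa)|$ prime is
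\begin{align*}
\big(\frakS\,\alpha_1\cdots\alpha_n+o(1)\big)\frac{N^n}{n\log N}.
\end{align*}
\end{corollary}

For general sets one has to allow a cofactor, and to find the smallest one that is locally possible. This leads to the following result, of which Theorem~\ref{thm:squares} is a special case. It is optimal up to the constant for the same reason as before.

\begin{theorem}[Prime factors of norm forms]
\label{thm:norm}
There is a constant $c=c(\bfom)>0$ with the following property. Let $\delta\in(0,1]$ and $N\geq N_0(\delta,\bfom)$, and suppose that $A_1,\dots,A_n\subset[N]$ satisfy $|A_1|\cdots|A_n|\geq\delta N^n$. Then there are $\gg_{\delta,\bfom} N^n/\log N$ points $\bfa\in A_1\times\dotsb\times A_n$ such that
\begin{align*}
P^+(\Phi(\bfa))\geq c\,|A_1|\cdots|A_n|.
\end{align*}
\end{theorem}

We now comment on the proofs. The outline of our treatment of Gowers uniform weights is that of Green and Sawhney~\cite{GS}: one sieves in $\OK$, applies Cauchy--Schwarz to the bilinear sums, and concatenates the resulting box norms. Our contribution here is to carry this out in every degree and without losing any factor of $\log N$. To that end we keep a sieve weight through the Cauchy--Schwarz step. We also observe that the primality of the short variable can be ignored on minor arcs, where there is a power to spare, while on major arcs an upper bound sieve is enough. It follows that a Gowers norm of size $o(1)$ already forces cancellation. A bounded number of energy increment steps then replaces arbitrary weights by structured ones, to which we apply a theorem of Kai~\cite{Kai} on the Gowers uniformity of prime elements.

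The local problem asks for a point of a product set at which the product of the local absolute values of $\Phi$ is large. For $n\geq3$ we solve it one prime at a time, with a summable loss. For $n=2$ that loss would not be summable, and we appeal in addition to a theorem of Green and Walker~\cite{GW} on greatest common divisors, which is based on the method of Koukoulopoulos and Maynard~\cite{KM}.

Our results have two limitations. Since we use the qualitative concatenation theorem of Tao and Ziegler~\cite{TZ}, we obtain no explicit value for $N_0$. Also, the factorization of $\Phi$ over a number field is essential to the argument, which says nothing about $ab+1$.

\section{Notation}
\label{sec:notat}

Implicit constants may always depend on $K$ and $\bfom$, and further dependencies are announced where they occur. The symbol $o(1)$ refers to the limit $N\to\infty$, and $c$ denotes a small positive constant. We write $e(\xi)=e^{2\pi i\xi}$, and $\|\xi\|_\T$ for the distance from $\xi$ to $\Z$. We put
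\begin{align*}
X=N^n,\qquad I=[-N,N]\cap\Z,\qquad d=[\OK:\Z\omega_1+\dotsb+\Z\omega_n].
\end{align*}
For $x\in K$ we let $\|x\|$ be the largest absolute value of a coordinate of $x$ in the basis $\bfom$. A box in a lattice is a product of intervals with respect to a given basis. We recall Mertens' estimate $V(z)\asymp1/\log z$.

Given $f_1,\dots,f_n:I\to[-1,1]$, extended by zero to $\Z$, we define $F:\OK\to[-1,1]$ by $F(\bfa\cdot\bfom)=f_1(a_1)\cdots f_n(a_n)$ for $\bfa\in\Z^n$, and $F=0$ elsewhere.

The Gowers norms of a real function $f$ on a finite abelian group $G$ are given by
\begin{align*}
\|f\|_{U^s}^{2^s}=\E_{x\in G,\,\bfh\in G^s}\prod_{\bfe\in\{0,1\}^s}f(x+\bfe\cdot\bfh)\qquad(s\geq2),
\end{align*}
and they are non-decreasing in $s$. Functions on $I$ or $I^n$ are viewed as functions on $\Z/5N\Z$ or its $n$-th power, and then only cubes that lift to the integers contribute. We use the Gowers--Cauchy--Schwarz inequality~\cite[Appendix~B]{GT:Linear}, in particular in the following form. If $h$ is a real function on a product of $s$ finite sets, and $G_j$ is bounded by $1$ and independent of the $j$-th variable, then
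\begin{align}
\label{eq:box}
\big|\E_{\bft}\,h(\bft)G_1(\bft)\cdots G_s(\bft)\big|^{2^s}
\leq\E_{\bft^0,\bft^1}\prod_{\bfe\in\{0,1\}^s}h(\bft^{\bfe}),
\end{align}
where $\bft^{\bfe}=(t_1^{e_1},\dots,t_s^{e_s})$.

\section{Sieve estimates}
\label{sec:sieve}

All of our sieve estimates come from the fundamental lemma, in the following form.

\begin{lemma}
\label{lem:fund}
Let $k\geq1$, $C,y\geq2$ and $u\geq4$. For each prime $p<y$, let $Y_p$ be a subset of $(\Z/p\Z)^k$ of density $g(p)\leq\min(C/p,1-1/C)$. In any box of $\Z^k$ with sides at least $y^u$, the proportion of points whose reductions avoid every $Y_p$ is
\begin{align*}
\big(1+O_{C,k}(e^{-u/6})\big)\prod_{p<y}(1-g(p)).
\end{align*}
\end{lemma}

\begin{proof}
For $r \mid W(y)$ with $r\leq y^{u/4}$, the proportion of points that reduce into $Y_p$ for all $p\mid r$ is $\prod_{p\mid r}g(p)+O(ry^{-u})$. We apply~\cite[Fundamental Lemma~6.3]{IK} with level $y^{u/4}$. The remainders add up to $O(y^{-u/2})$, which is acceptable because the product is $\gg(\log 2y)^{-O(1)}$.
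\end{proof}

We first record some upper bounds, in which constants may depend on the fixed ideals $\fb$ and $\fk$. Let $\fb$ be a fractional ideal with a fixed basis, let $\calB\subset\fb$ be a box with sides at least $M\geq2$, and let $q\leq M^{1/2}$ and $z\geq2$. Sifting by the primes $p<\min(z,M^{1/10})$ not dividing $q$, we obtain for every $m_0 \in \fb$
\begin{align}
\label{eq:BT}
\#\{m\in\calB \cap (m_0 + q\fb): m\fb^{-1}\text{ is $z$-rough}\}
\ll\frac{|\calB|}{\varphi(q)^n\log\min(z,M)}.
\end{align}

Fix a set of representatives of the ideal classes. By Dirichlet's unit theorem, every nonzero ideal $\fd\subset\OK$ can be written as $\fd=\pi\fa^{-1}$, where $\fa$ is one of the representatives and all the conjugates of $\pi\in\fa$ have size $\asymp(\Nm\fd)^{1/n}$. The elements $x\in\fd\fk$ with $\|x\|\leq N$ then take the form
\begin{align}
\label{eq:factor}
x=\pi m,\qquad m\in\fb=\fa^{-1}\fk,\qquad\|m\|\ll(X/\Nm\fd)^{1/n},
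\end{align}
and we have $x(\fd\fk)^{-1}=m\fb^{-1}$. Consequently
\begin{align}
\label{eq:mult}
\#\{x\in\fd\fk:0<\|x\|\leq N\}&\ll X/\Nm\fd,\\
\label{eq:multrough}
\#\{x\in\fd\fk:\|x\|\leq N,\ x(\fd\fk)^{-1}\text{ is $z$-rough}\}&\ll\frac{X}{\Nm\fd\,\log z},
\end{align}
the latter for $3\leq z\leq X/\Nm\fd$. By fixing all coordinates but one, we also see that
\begin{align}
\label{eq:smallnorm}
\#\{x\in\OK:\|x\|\leq N,\ |\Nm_{K/\Q}(x)|\leq Y\}\ll N^{n-1}Y^{1/n}\qquad(Y\geq1).
\end{align}

Let $1_{\calP}(x)$ be the indicator of those $x\in\fk$ for which $x\fk^{-1}$ is a prime ideal of degree one. We claim that
\begin{align}
\label{eq:logweight}
\sum_{\|x\|\leq N}\big|\Lambda^{\fk}(x)-1_{\calP}(x)\log X\big|=o(X),
\qquad
\sum_{\|x\|\leq N}\Lambda^{\fk}(x)\ll X.
\end{align}
Indeed, elements of norm at most $X(\log X)^{-2n}$ are negligible by~\eqref{eq:smallnorm}. Among the others, each ideal $x\fk^{-1}$ occurs $X^{o(1)}$ times by~\eqref{eq:mult}, and only $X^{1/2+o(1)}$ of these ideals have a proper prime power as their norm. Finally, by~\eqref{eq:multrough} there remain $O(X/\log X)$ elements with $1_{\calP}(x)=1$, and for them $\Lambda^{\fk}(x)=\log X+O(\log\log X)$.

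Next we show that sifting by large primes is invisible to products of functions that are each invariant in some direction. For a fractional ideal $\fb$ and $w\leq y$, define
\begin{align*}
\nu_{w,y}(m)=\frac{V(w)}{V(y)}\,1\big[\,m\notin\fp\fb\text{ whenever }\fp\mid p,\ w\leq p<y\,\big]\qquad(m\in\fb).
\end{align*}

\begin{lemma}
\label{lem:direction}
Let $s\geq1$, $2^{s+1}n\leq w\leq y$, $u\geq4$, and let $H\geq y^u$ be an integer. Let $\calB \subset \fb$ be a translate of a box with sides at least $H$ in a sublattice of $\fb$, whose index has only prime factors less than $w$. Let $v_1,\dots,v_s\in\fb$, and suppose that $|\calB\triangle(\calB+\bft\cdot\bfv)|\leq\eta|\calB|$ for all $\bft\in[H]^s$. Let $E$ be the set of primes $p\in[w,y)$ such that $v_j\in\fp\fb$ for some $j$ and some $\fp\mid p$, and put $\sigma=1/w+\sum_{p\in E}1/p$. If each $G_j:\fb\to[-1,1]$ is invariant under translation by $v_j$, then
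\begin{align*}
\E_{m\in\calB}\,(\nu_{w,y}(m)-1)\,G_1(m)\cdots G_s(m)\ll_s(\sigma+e^{-u/6})^{2^{-s}}+\eta\log y .
\end{align*}
The implicit constant does not depend on $\fb$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_{w,y}$. By Lemma~\ref{lem:fund} we have $\E_{\calB}\,\nu\ll1$, so we may assume that $\sigma\leq1$. At a cost of $O(\eta\log y)$ we may replace $m$ by $m+\bft\cdot\bfv$ and average over $\bft\in[H]^s$. We apply~\eqref{eq:box} for each $m$, followed by H\"older's inequality, and we expand the product. It is then enough to show that for every $\mathcal{S}\subset\{0,1\}^s$,
\begin{align}
\label{eq:correl}
\E_{m\in\calB}\,\E_{\bft^0,\bft^1\in[H]^s}\prod_{\bfe\in\mathcal{S}}\nu(m+\bft^{\bfe}\cdot\bfv)=1+O(\sigma+e^{-u/6}).
\end{align}
Let $w\leq p<y$, and choose the $n+2s$ integer variables uniformly modulo $p$, so that $m$ is uniform in $\fb/p\fb$. For $\fp\mid p$ and $\bfe\in\mathcal{S}$, the event $m+\bft^{\bfe}\cdot\bfv\in\fp\fb$ has probability $1/\Nm\fp$. Two such events with different $\fp$ are independent. Two events with the same $\fp$ and $\bfe\neq\bfe'$ together force $(\bft^{\bfe}-\bft^{\bfe'})\cdot\bfv\in\fp\fb$, so they have joint probability at most $p^{-2}$ when $p\notin E$. The probability that none of the events occurs is therefore
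\begin{align*}
\big(1+O(p^{-2}+1_E(p)p^{-1})\big)\prod_{\fp\mid p}(1-1/\Nm\fp)^{|\mathcal{S}|},
\end{align*}
and~\eqref{eq:correl} follows from Lemma~\ref{lem:fund}.
\end{proof}

From now on we let $w_0$ be a number exceeding $8n$, $d$ and all the $|\Nm_{K/\Q}(\omega_i)|$.

\begin{lemma}
\label{lem:compare}
Let $w_0\leq w\leq y\leq N^{1/10}$, and let $q$ be a multiple of $W(w)\Nm\fk$ all of whose prime factors are less than $w$. Let $\calC\subset I^n$ be a product of $n$ arithmetic progressions with difference $q$ and lengths at least $N^{3/4}$. Then $\Lambda_w^{\fk}(\bfa\cdot\bfom)$ is constant on $\calC$, and
\begin{align*}
\sum_{\bfa\in\calC}\big((\Lambda^{\fk}_y-\Lambda^{\fk}_w)F\big)(\bfa\cdot\bfom)
\ll\big(w^{-1/4}+e^{-c\log N/\log y}+N^{-1/5}\big)\sum_{\bfa\in\calC}\Lambda^{\fk}_w(\bfa\cdot\bfom).
\end{align*}
The constants do not depend on $\fk$ or $q$.
\end{lemma}

\begin{proof}
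The function $\Lambda^{\fk}_w$ is invariant under $W(w)\fk$, which contains $q\OK$. If it vanishes on $\calC\cdot\bfom$, then so does $\Lambda^{\fk}_y$. Otherwise $\calC\cdot\bfom\subset\fk$, and on this set $\Lambda^{\fk}_y=\Lambda^{\fk}_w\nu_{w,y}$. We apply Lemma~\ref{lem:direction} with $\fb=\fk$, $s=2$, $H=\lceil N^{1/2}\rceil$ and $v_j=q\omega_j$, for which $E$ is empty. This is allowed because $f_2(a_2)\cdots f_n(a_n)$ is invariant under $v_1$, and $f_1(a_1)$ under $v_2$.
\end{proof}

The mean value of $\Lambda^{\fk}_w(\bfa\cdot\bfom)$ over $\Z^n$ is at most $d/\kappa$. Summing over the residue classes modulo $q=W(w)\Nm\fk$, we deduce that for $\fk$ and $w$ fixed as in Theorem~\ref{thm:asympt}, and $w\leq y\leq N^{1/10}$,
\begin{align}
\label{eq:compare}
\sum_{x}(\Lambda^{\fk}_y-\Lambda^{\fk}_w)(x)F(x)\ll\big(w^{-1/4}+e^{-c\log N/\log y}+o(1)\big)X,
\end{align}
with constants depending only on $\bfom$.

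\section{Bilinear sums without logarithmic loss}
\label{sec:bilinear}

In this section $N$ tends to infinity along some sequence, and the functions $f_i:I\to[-1,1]$ depend on $N$. We call $f_i$ \emph{uniform} when $\|f_i\|_{U^s}=o(1)$ for every fixed $s$. We fix $\fk$ and $\rho\in(0,1/10)$, and we let constants depend on both. We write $\calP(P)$ for the set of prime ideals of degree one with norm in $[P,2P)$. Our goal is the following estimate.

\begin{proposition}
\label{prop:typeII}
Suppose that one of the $f_i$ is uniform. Then, uniformly for $N^\rho\leq P\leq X^{1/2-\rho}$,
\begin{align*}
\sum_{\fp\in\calP(P)}\ \sum_{\substack{x\in\fp\fk\\ x(\fp\fk)^{-1}\text{ is $2P$-rough}}}F(x)=o\Big(\frac{X}{\log^2X}\Big).
\end{align*}
\end{proposition}

We may assume that $f_1$ is uniform, that $P$ is a given function of $N$, and that $\fp$ is restricted to one ideal class. Write each such ideal as $\fp=\pi\fa^{-1}$ in the manner of~\eqref{eq:factor}, and let $\Pi\subset\fa$ be the set of elements $\pi$ so chosen. Put
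\begin{align*}
L=P^{1/n},\qquad M=N/L,\qquad T=N/L^2,\qquad Z=N^{\rho/(10n)},
\end{align*}
so that $T\geq N^{2\rho}$ and $Z\leq\min(L,T)^{1/10}$. We have $\|\pi\|\asymp L$ on $\Pi$, and $|\Pi|\asymp L^n/\log L$ by the prime ideal theorem for ideal classes. The sum to be estimated is
\begin{align}
\label{eq:S}
\Sigma=\sum_{m\in\calB}\beta(m)\sum_{\pi\in\Pi}F(\pi m),
\qquad\beta(m)=1[\,m\fb^{-1}\text{ is $2P$-rough}\,],
\end{align}
where $\calB$ is a box of $\fb=\fa^{-1}\fk$ with sides $\asymp M$ that contains the support of every function $m\mapsto F(\pi m)$.

Below, $(\pi,\pi')$ denotes a uniformly random element of $\Pi^2$. For $q\leq Z$, the bound~\eqref{eq:BT} shows that
\begin{align}
\label{eq:class}
\Prob(\pi\in\pi_0+q\fa)\ll\varphi(q)^{-n}\qquad(\pi_0\in\fa).
\end{align}
We say that a sequence of random variables $Y_N \in [0,\infty]$ is \emph{tight} when $\limsup_N\Prob(Y_N>C)$ tends to $0$ as $C\to\infty$.

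\begin{lemma}
\label{lem:D}
Let $D$ be a fixed integer-valued quadratic form of rank at least two on $\fa^2$, evaluated at $(\pi,\pi')$. Then:
\begin{enumerate}
\item $\Prob(D=0)\leq L^{-1}N^{o(1)}$, and $\Prob(D=k)\leq L^{-2}N^{o(1)}$ uniformly for $k\neq0$;
\item $\Prob(q\mid D)\ll q^{-1/2}$ for $q\leq Z$;
\item $L^2/|D|$ is tight.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:rep} and the size of $\Pi$. The same lemma, applied to a box of side $q$ and to the $O(q)$ multiples of $q$ that $D$ can take there, shows that $D$ has $O_\eps(q^{2n-1+\eps})$ zeros modulo $q$. Together with~\eqref{eq:class} this gives the second claim. Finally, $(\pi,\pi')/L$ lies in a fixed compact set. By~\eqref{eq:BT}, it falls in a given cube of fixed side $\eta$ with probability $O(\eta^{2n})$ when $N$ is large. The third claim follows because the real zero set of $D$ is closed and has measure zero.
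\end{proof}

The next lemma says that a sum of enough random progressions with differences $D$ is essentially as spread out as an interval of length $N$. It is here that a logarithmic loss has to be avoided.

\begin{lemma}
\label{lem:spread}
Fix an integer $r\geq20n/\rho$ and $\eps\in(0,1]$. Let $D_1,\dots,D_r$ be forms as in Lemma~\ref{lem:D}, evaluated at $r$ independent random elements of $\Pi^2$. Let $\gamma$ be the proportion of integer tuples $(t_i,t_i')_{i\leq r}$ with $|t_i|,|t_i'|\leq\eps T$ such that $\sum_it_iD_i=\sum_it_i'D_i$. Then $N\gamma$ is tight.
\end{lemma}

\begin{proof}
We let constants depend on $r$, $\eps$ and the forms. By orthogonality,
\begin{align*}
\gamma=\int_\T\prod_{i=1}^r\calK(\xi D_i)\,\mathrm{d}\xi,
\qquad
\calK(\xi)=\big|\E_{|t|\leq\eps T}\,e(t\xi)\big|^2\ll\min\big(1,(T\|\xi\|_\T)^{-2}\big).
\end{align*}
Let $B\asymp L^2$ be an upper bound for the $|D_i|$, so that $BT\asymp N$. Let $\frakM$ be the union of the arcs $|\xi-a/q|\leq Z/(qBT)$ with $q\leq Z$ and $(a,q)=1$.

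If $\xi\notin\frakM$, Dirichlet's theorem provides a reduced fraction with $Z<q\leq BT/Z$ and $|\xi-a/q|\leq q^{-2}$. The sum of $\calK(\xi k)$ over $q$ consecutive integers $k$ is then $O(1+q/T)$, and hence
\begin{align*}
\frac1B\sum_{|k|\leq B}\calK(\xi k)\ll\frac1q+\frac1B+\frac1T+\frac{q}{BT}\ll\frac1Z .
\end{align*}
By Lemma~\ref{lem:D}(1) we get $\E\,\calK(\xi D_i)\ll Z^{-1/2}$. By independence, the contribution $\gamma'$ of $\T\smallsetminus\frakM$ to $\gamma$ satisfies $\E\gamma'\ll Z^{-r/2}\leq1/N$.

On the arc around $a/q$ we have $|(\xi-a/q)D_i|\leq1/(2q)$. If $q\nmid D_i$ for some $i$, the integrand is therefore $O(Z^2/T^2)$. Since $\frakM$ has measure $O(Z^2/N)$, such arcs contribute $O(1/N)$ in total. If $q$ divides every $D_i$, we keep only the first factor and find that the arc contributes $O(1/(T|D_1|))$. Altogether
\begin{align*}
N\gamma\ll1+N\gamma'+\frac{L^2}{|D_1|}\sum_{q\leq Z}q\,1[\,q\mid D_1,\dots,q\mid D_r\,].
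\end{align*}
The last sum has expectation $\ll\sum_qq^{1-r/2}\ll1$ by Lemma~\ref{lem:D}(2). We conclude by Markov's inequality and Lemma~\ref{lem:D}(3).
\end{proof}

We now recall the concatenation theorem. A progression of rank $r$ is a multiset $Q=\{\sum_{i\leq r}t_iD_i:|t_i|\leq T_i\}$ of integers, and $\eps Q$ is obtained by replacing each $T_i$ by $\eps T_i$. For a real function $g$ on a cyclic group $G$, put
\begin{align*}
\|g\|_{Q_1,\dots,Q_k}^{2^k}=\E_{b\in G}\,\E_{h_j^0,h_j^1\in Q_j}\prod_{\bfe\in\{0,1\}^k}g(b+h_1^{e_1}+\dotsb+h_k^{e_k}).
\end{align*}
The following is the Bessel inequality for box norms of~\cite[Theorem~1.24]{TZ}, for the action of $\Z$ on $G$.

\begin{proposition}[Tao--Ziegler]
\label{prop:TZ}
For $k,r\geq1$ there is a function $c_{k,r}(\eps)$, tending to $0$ with $\eps$, such that the following holds. Let $Q_{i,j}$ be progressions of rank at most $r$, where $i$ runs over a finite set and $j\in[k]$, and let $g:G\to[-1,1]$. If
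\begin{align*}
\E_{i,i'}\|g\|_{(\eps Q_{i,j}+\eps Q_{i',j'})_{j,j'\in[k]}}\leq\eps,
\end{align*}
then $\E_i\|g\|_{Q_{i,1},\dots,Q_{i,k}}\leq c_{k,r}(\eps)$.
\end{proposition}

To bring our problem into this form, let $\ell_i:\OK\to\Z$ be $d$ times the $i$-th coordinate in the basis $\bfom$, and define linear forms on $\fb$ by
\begin{align*}
\lambda_i(m)=\ell_i(\pi m),\qquad\lambda_{n+i}(m)=\ell_i(\pi'm)\qquad(1\leq i\leq n).
\end{align*}
Then
\begin{align}
\label{eq:product}
F(\pi m)F(\pi'm)=\prod_{j=1}^{2n}g_j(\lambda_j(m)),
\end{align}
where $g_i=g_{n+i}$ is supported on $d\Z$ and $g_i(da)=f_i(a)$.

Let $b_1,\dots,b_n$ be the basis of $\fb$. The pairing $(x,m)\mapsto\ell_i(xm)$ is nondegenerate and $n\geq2$, so for each $j\geq2$ the forms $\lambda_1$ and $\lambda_j$ are linearly independent for some $(\pi,\pi')\in\fa^2$. We may thus fix indices $k\neq l$, depending on $j$, such that
\begin{align*}
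v_j=\lambda_j(b_l)b_k-\lambda_j(b_k)b_l\in\fb
\end{align*}
makes $D_j=\lambda_1(v_j)$ a nonzero quadratic form in $(\pi,\pi')$. We define $v_1$ by the same formula, with any $k\neq l$. Each $v_j$ is a nonzero linear function of $\pi$ or of $\pi'$, and on $\Pi^2$ we have
\begin{align}
\label{eq:vj}
\lambda_j(v_j)=0,\qquad\|v_j\|\ll L.
\end{align}
The forms $D_j$ have rank at least two. To see this, write each $\ell_i$ as a linear combination of the embeddings $\tau:K\to\C$, and express $D_j=\lambda_1(b_k)\lambda_j(b_l)-\lambda_1(b_l)\lambda_j(b_k)$ in the coordinates $\tau(\pi),\tau(\pi')$. No square of a coordinate survives, which is impossible for a form of rank one.

\begin{lemma}
\label{lem:unweighted}
We have $\E_{\pi,\pi'}\big|\E_{m\in\calB}F(\pi m)F(\pi'm)\big|=o(1)$.
\end{lemma}

\begin{proof}
Put $k=2n-1$ and $Q_j=\{tD_j:|t|\leq T\}$ for $2\leq j\leq2n$. The sum of~\eqref{eq:product} over $\calB$ equals the sum over all of $\fb$. We may therefore replace $m$ by $m+\sum_{j\geq2}t_jv_j$ and average over $|t_j|\leq T$. Since $TL=M$, only those $m$ in a box $\calB'$ with sides $O(M)$ contribute. By~\eqref{eq:vj}, the $j$-th factor does not depend on $t_j$. Hence~\eqref{eq:box} and H\"older's inequality give
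\begin{align*}
\big|\E_{m\in\calB}F(\pi m)F(\pi'm)\big|^{2^k}\ll\E_{m\in\calB'}\Gamma(\lambda_1(m)),
\end{align*}
where
\begin{align*}
\Gamma(b)=\E_{h_j^0,h_j^1\in Q_j}\prod_{\bfe}g_1\Big(b+\sum_{j\geq2}h_j^{e_j}\Big)\geq0.
\end{align*}

The coefficient vector of $\lambda_1$ is the image of $\pi$ under a fixed injective homomorphism $\fa\to\Z^n$. Also $\pi$ is primitive in $\fa$, because $\pi\fa^{-1}$ has prime norm and $n\geq2$. This vector therefore has length $\asymp L$, and its entries have bounded greatest common divisor. Thus the kernel of $\lambda_1$ is a lattice of rank $n-1$ and covolume $\gg L$. It contains $n-1$ independent vectors of length $\ll L\leq M$, so $\lambda_1$ takes each value $\ll M^{n-1}/L=M^n/N$ times on $\calB'$. We deduce that
\begin{align}
\label{eq:boxcontrol}
\big|\E_{m\in\calB}F(\pi m)F(\pi'm)\big|\ll\|g_1\|_{Q_2,\dots,Q_{2n}}.
\end{align}
Here we view $g_1$ as a function on $\Z/C_1N\Z$, with a constant $C_1$ so large that no wraparound occurs in any of the norms of this proof.

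Let $r$ be a power of two. Given $r$ independent pairs $(\pi_i,\pi_i')$ and $\eps\in(0,1]$, consider the $k^r$ progressions
\begin{align}
\label{eq:sums}
\eps Q_{j_1}(\pi_1,\pi_1')+\dotsb+\eps Q_{j_r}(\pi_r,\pi_r')\qquad(2\leq j_1,\dots,j_r\leq2n),
\end{align}
and let $\mathcal{A}(r,\eps)$ be the expectation of the associated box norm of $g_1$. By Proposition~\ref{prop:TZ}, if $\mathcal{A}(2r,\eps)=o(1)$ for every fixed $\eps$, then the same is true of $\mathcal{A}(r,\eps)$. In view of~\eqref{eq:boxcontrol}, it is enough to prove that $\mathcal{A}(r,\eps)=o(1)$ when $r$ is the least power of two above $20n/\rho$.

Fix $\eta>0$ and write $s=k^r$. By Lemma~\ref{lem:spread} there is a constant $C$ such that for large $N$, with probability at least $1-\eta$, we have $\gamma\leq C/N$ for each of the progressions~\eqref{eq:sums}. By Cauchy--Schwarz, the difference of two random elements of such a progression takes any given value with probability at most $C/N$. The $2^s$-th power of the box norm is then
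\begin{align*}
\ll\Big(\frac CN\Big)^s\sum_{\bfh\in\Z^s}\bigg|\frac1N\sum_{b\in\Z}\prod_{\bfe\in\{0,1\}^s}g_1(b+\bfe\cdot\bfh)\bigg|
\ll C^s\|f_1\|_{U^{s+1}}^{2^s}=o(1),
\end{align*}
by Cauchy--Schwarz over the $O(N^s)$ relevant values of $\bfh$. Since box norms of $g_1$ never exceed $1$ and $\eta$ is arbitrary, the lemma follows.
\end{proof}

\textit{Proof of Proposition~\ref{prop:typeII}.}
Fix a large $w$, and put $y=N^{1/\log w}\leq Z$ and $\nu=\nu_{w,y}$. Then $\beta\ll\nu\,(\log w)^2/\log N$, while $\sum_{\calB}\beta\ll M^n/\log N$ by~\eqref{eq:BT}. Since $M^n|\Pi|\ll X/\log X$, an application of Cauchy--Schwarz to~\eqref{eq:S} yields
\begin{align}
\label{eq:CS}
\Sigma^2\ll\frac{X^2(\log w)^2}{\log^4X}\ \E_{\pi,\pi'}\E_{m\in\calB}\,\nu(m)F(\pi m)F(\pi'm).
\end{align}

To remove $\nu$ we apply Lemma~\ref{lem:direction} to the product~\eqref{eq:product}, with $s=2n$, the vectors $v_1,\dots,v_{2n}$, $H=\lceil N^\rho\rceil$ and $u=\rho\log w$. We may take $\eta\ll HL/M\ll N^{-\rho}$. As $v_j$ is a fixed nonzero linear map, its reduction modulo $\fp\fb$ is nonzero for all $\fp\mid p$ with $p\geq w$, provided that $w$ is large. The condition $v_j\in\fp\fb$ then confines $\pi$ or $\pi'$ to a proper subspace of $\fa/p\fa$. By~\eqref{eq:class} we get $\Prob(p\in E)\ll1/p$, and so $\E\sigma\ll1/w$.

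By Jensen's inequality, replacing $\nu$ by $1$ changes the average in~\eqref{eq:CS} by $O(w^{-c})+o(1)$. Lemma~\ref{lem:unweighted} now gives
\begin{align*}
\limsup_{N\to\infty}\frac{\Sigma^2\log^4X}{X^2}\ll w^{-c}(\log w)^2,
\end{align*}
and we let $w$ tend to infinity.
\qed

\section{Prime values in dense variables}
\label{sec:primes}

In this section we prove Theorem~\ref{thm:asympt}. We fix $\fk$ and let constants depend on it. We set $z=\exp((\log N)^{1/10})$ and
\begin{align*}
\Delta(\bfa)=(\Lambda^{\fk}-\Lambda^{\fk}_z)(\bfa\cdot\bfom),
\qquad
\mathcal{T}(f_1,\dots,f_n)=\frac1X\sum_{\bfa\in I^n}\Delta(\bfa)f_1(a_1)\cdots f_n(a_n).
\end{align*}
Note that $\sum_{I^n}|\Delta|\ll X$, by~\eqref{eq:logweight} and~\eqref{eq:multrough}. We begin with the case of a uniform weight, where we sieve in the manner of~\cite{DFI} and~\cite[Section~3]{GS}.

\begin{proposition}
\label{prop:control}
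For every $\eta>0$ there exist $s\geq2$ and $\eps>0$ such that, for large $N$, we have $|\mathcal{T}(f_1,\dots,f_n)|\leq\eta$ whenever $f_1,\dots,f_n:I\to[-1,1]$ and $\min_i\|f_i\|_{U^s}^{2^s}\leq\eps$.
\end{proposition}

\begin{proof}
Since the Gowers norms are non-decreasing in $s$, it suffices to show that $\mathcal{T}=o(1)$ along any sequence for which one of the $f_i$ is uniform. That function has sum $o(N)$ on every fixed residue class, so $\sum_x\Lambda^{\fk}_w(x)F(x)=o(X)$ for every fixed $w$. Using~\eqref{eq:compare} and letting $w\to\infty$, we obtain $\sum_x\Lambda^{\fk}_z(x)F(x)=o(X)$. By~\eqref{eq:logweight}, it remains to prove that $\sum_x1_{\calP}(x)F(x)=o(X/\log X)$.

Fix $\rho\in(0,1/10)$ and put $y=N^\rho$. In this proof the implicit constants do not depend on $\rho$. For $x\in\fk$ write $\fn=x\fk^{-1}$, and let $R(x)=1[\,\fn\text{ is $y$-rough}\,]=\kappa V(y)\Lambda^{\fk}_y(x)$. The same use of~\eqref{eq:compare} gives
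\begin{align}
\label{eq:rough}
\sum_xR(x)F(x)\ll\big(\rho^{-1}e^{-c/\rho}+o(1)\big)\frac{X}{\log X}.
\end{align}
Let $P$ run over the numbers $2^jy\leq X^{1/2-\rho}$ with $j\geq0$, and put
\begin{align*}
R'(x)=\sum_P\ \sum_{\fp\in\calP(P),\ \fp\mid\fn}1[\,\fn\fp^{-1}\text{ is $2P$-rough}\,].
\end{align*}
At most one term is nonzero, and $R'\leq R$. There are $O(\log X)$ values of $P$, so Proposition~\ref{prop:typeII} shows that $\sum_xR'(x)F(x)=o(X/\log X)$.

By considering a prime factor of $\fn$ of least norm, we see that $1_{\calP}(x)=R(x)-R'(x)$, except possibly in the following cases.
\begin{enumerate}
\item We have $\Nm\fn\leq2X^{1/2}$.
\item The ideal $\fn$ has a prime factor of degree at least two above some $p\geq y$.
\item The ideal $\fn$ is $y$-rough and divisible by $\fp\fp'$, where $\fp,\fp'\in\calP(P)$ for some $P$, possibly with $\fp=\fp'$.
\item The ideal $\fn$ is composite and $X^{1/2-\rho}$-rough.
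\end{enumerate}
We count the elements with $\|x\|\leq N$ in each case. By~\eqref{eq:smallnorm} and~\eqref{eq:mult}, the first two cases account for $O(X/N^{1/2}+X/y)$ elements. By~\eqref{eq:multrough}, the third accounts for
\begin{align*}
\ll\frac{X}{\log y}\sum_P\frac1{\log^2P}=o\Big(\frac{X}{\log X}\Big)
\end{align*}
elements, and the fourth for
\begin{align*}
\ll\frac{X}{\log X}\sum_{X^{1/2-\rho}\leq p\ll X^{1/2}}\frac1p\ll(\rho+o(1))\frac{X}{\log X}.
\end{align*}
Combining these bounds with~\eqref{eq:rough} and letting $\rho\to0$ finishes the proof.
\end{proof}

For structured weights we use Kai's theorem. It is stated for $\fk=\OK$ as~\cite[Theorem~2.2]{Kai}, and the body of that paper works with the von Mangoldt function of an arbitrary fractional ideal. (Principal ideals, which are all that Theorem~\ref{thm:squares} requires, reduce to $\OK$ by scaling.)

\begin{proposition}[Kai]
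\label{prop:Kai}
Let $s\geq2$, and let $h$ be the restriction of $\Lambda^{\fk}-\Lambda^{\fk}_z$ to $\{x\in\fk:\|x\|\leq N\}$, extended by zero. Then
\begin{align*}
\sum_{x\in\fk,\ \bfh\in\fk^s}\ \prod_{\bfe\in\{0,1\}^s}h(x+\bfe\cdot\bfh)=o(X^{s+1}).
\end{align*}
\end{proposition}

Kai saves an arbitrary power of $\log N$, but we do not need this. The indicator of a subgroup of finite index is an average of characters, and multiplication by a character preserves the $U^s$ norm. Restricting to $\Z\omega_1+\dotsb+\Z\omega_n$, we conclude that
\begin{align}
\label{eq:Kai}
\|\Delta1_{I^n}\|_{U^s}=o(1)\qquad\text{for every fixed $s$}.
\end{align}

Let $G=\Z/5N\Z$. A \emph{dual function} of order $s$ is a function of the form
\begin{align*}
\mathcal{D}h(b)=\E_{\bft\in G^s}\prod_{\bfe\in\{0,1\}^s\smallsetminus\{0\}}h(b+\bfe\cdot\bft),\qquad h:G\to[-1,1].
\end{align*}
The next lemma is the energy increment argument of Trevisan, Tulsiani and Vadhan~\cite{TTV}.

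\begin{lemma}
\label{lem:energy}
Let $s\geq2$ and $\eps\in(0,1)$. Every $f:I\to[-1,1]$ can be written as $f=g+2h$, where $g,h:I\to[-1,1]$ and $\|h\|_{U^s}^{2^s}\leq\eps$, and where $g=\Psi(\phi_1,\dots,\phi_k)$ on $I$. Here $k\leq\eps^{-2}$, the $\phi_j$ are dual functions of order $s$, and $\Psi$ is a continuous function on $[-1,1]^k$ that depends only on $k$ and $\eps$.
\end{lemma}

\begin{proof}
Start with $g=0$, and put $h=\frac12(f-g)1_I$. If $\E_G\,h\,\mathcal{D}h=\|h\|_{U^s}^{2^s}$ exceeds $\eps$, replace $g$ by the truncation of $g+\eps\mathcal{D}h$ to $[-1,1]$. Truncation only brings a function closer to $f$, so this lowers $\E_G1_I(f-g)^2$ by at least $4\eps^2-\eps^2$. The process therefore stops after at most $\eps^{-2}$ steps.
\end{proof}

\begin{proposition}
\label{prop:cut}
We have $\mathcal{T}(f_1,\dots,f_n)=o(1)$, uniformly for $f_1,\dots,f_n:I\to[-1,1]$.
\end{proposition}

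\begin{proof}
Given $\eta>0$, take $s$ and $\eps$ from Proposition~\ref{prop:control}, and decompose $f_i=g_i+2h_i$ by Lemma~\ref{lem:energy}. Replacing one function at a time, we find that for large $N$
\begin{align*}
|\mathcal{T}(f_1,\dots,f_n)-\mathcal{T}(g_1,\dots,g_n)|\leq2n\eta .
\end{align*}
By Weierstrass' theorem, $g_1(a_1)\cdots g_n(a_n)$ is within $\eta$ of a linear combination of monomials $\prod_{j\leq J}\mathcal{D}h'_j(a_{i_j})$, whose number, degrees and coefficients are bounded independently of $N$. This approximation costs $O(\eta)$, since $\sum_{I^n}|\Delta|\ll X$.

We treat a monomial as in~\cite[Section~6]{GT:Primes}. Let $\bfv=(v_1,\dots,v_s)$ with $v_l\in G^n$. In the definition of $\mathcal{D}h'_j$, shift the $l$-th averaging variable by the $i_j$-th coordinate of $v_l$. Averaging over $\bfv$, we obtain
\begin{align*}
\prod_{j\leq J}\mathcal{D}h'_j(a_{i_j})=\E_{\bft_1,\dots,\bft_J\in G^s}\,\E_{\bfv}\prod_{\bfe\neq0}H_{\bfe}(\bfa+\bfe\cdot\bfv),
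\qquad
H_{\bfe}(\bfa)=\prod_{j\leq J}h'_j(a_{i_j}+\bfe\cdot\bft_j).
\end{align*}
By the Gowers--Cauchy--Schwarz inequality on $G^n$ and~\eqref{eq:Kai}, each monomial contributes $o(1)$. Hence $\mathcal{T}(f_1,\dots,f_n)\ll\eta+o(1)$, as required.
\end{proof}

\textit{Proof of Theorem~\ref{thm:asympt}.}
Combine Proposition~\ref{prop:cut} with~\eqref{eq:compare} for $y=z$.
\qed
\smallskip

\textit{Proof of Corollary~\ref{cor:equid}.}
Take $\fk=\OK$. For $p\nmid d$, the element $\bfa\cdot\bfom$ is equidistributed in $\OK/p\OK$. The mean value $\frakS$ of $\Lambda^{\OK}_w(\bfa\cdot\bfom)$ is therefore independent of $w\geq w_0$, and it is positive unless $\Phi$ has a fixed prime divisor. By periodicity, the sum of this function over $\prod_i(A_i\cap[N])$ is $(\frakS\alpha_1\cdots\alpha_n+o(1))X$. We apply Theorem~\ref{thm:asympt}, let $w\to\infty$, and remove the logarithmic weight by~\eqref{eq:logweight}.
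\qed

\section{The local problem}
\label{sec:local}

For a prime $p$ let $\Omega_p=\Z_p$ be the ring of $p$-adic integers, and let $\Omega_\infty=(0,1]$. For a finite set $S$ of places of $\Q$, we equip $\Omega_S=\prod_{v\in S}\Omega_v$ with its natural probability measure $\mu$, and we write $|\Phi(\bfa)|_S=\prod_{v\in S}|\Phi(\bfa_v)|_v$ for $\bfa\in\Omega_S^n$. A \emph{cell} is a product of $p$-adic balls and, if $\infty \in S$, a half-open interval. A \emph{step function} is a non-negative linear combination of indicators of cells.

\begin{proposition}
\label{prop:local}
Let $E_1,\dots,E_n\subset\Omega_S$ be non-empty finite unions of cells. Then
\begin{align*}
\sup_{\bfa\in E_1\times\dotsb\times E_n}|\Phi(\bfa)|_S\gg\mu(E_1)\cdots\mu(E_n),
\end{align*}
with a constant that does not depend on $S$.
\end{proposition}

We deduce this from inequalities of the form
\begin{align}
\label{eq:tensor}
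\sup_{\bfa}\,G(\bfa)\prod_{i=1}^nf_i(a_i)^{\theta}\geq c\prod_{i=1}^n\Big(\int f_i\Big)^{\theta},
\end{align}
valid for all step functions $f_i$ on a probability space. Such inequalities tensorize. If~\eqref{eq:tensor} holds on two spaces, with the same $\theta$ and with data $(G,c)$ and $(G',c')$, then it holds on their product with data $(G\otimes G',cc')$. Indeed, one applies the second inequality to the slices of the $f_i$, and then the first to the integrals of these slices.

Put $\theta_0=1-1/(2n)$. We start with a crude bound.

\begin{lemma}
\label{lem:crude}
Let $v$ be a place, and let $(k,\theta)$ be $(n,1)$ or $(n-1,\theta_0)$. Suppose that whenever all the variables of $G:\Omega_v^n\to[0,\infty)$ but one are fixed, it takes the form $t\mapsto\prod_{j=1}^k|t-z_j|_v$ with $z_j\in\overline{\Q}_v$. Then~\eqref{eq:tensor} holds with a constant $c>0$ depending only on $n$.
\end{lemma}

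\begin{proof}
We may assume that $\int f_i=1$ for all $i$, and that $H=\max f_1\geq1$ is the smallest of the maxima of the $f_i$. Choose $a_2,\dots,a_n$ at which $f_2,\dots,f_n$ are maximal, regard $G$ as a function of the first variable, and put $\lambda=\sup Gf_1^\theta$. If $f_1(t)>\tau$, then $t$ is within $(\lambda\tau^{-\theta})^{1/k}$ of some $z_j$. Since $\theta<k$, it follows that
\begin{align*}
1=\int_0^H\mu(f_1>\tau)\,\mathrm{d}\tau\leq2k\int_0^H(\lambda\tau^{-\theta})^{1/k}\,\mathrm{d}\tau\ll_n\lambda^{1/k}H^{1-\theta/k}.
\end{align*}
The supremum in~\eqref{eq:tensor} is thus at least $\lambda H^{\theta(n-1)}\gg_nH^{\theta n-k}\geq1$.
\end{proof}

The coefficient of $a_i^n$ in $\Phi$ is $\Nm_{K/\Q}(\omega_i)\neq0$. The same proof therefore gives~\eqref{eq:tensor} for $G=|\Phi|_v$ and $\theta=1$, with a constant $c_v>0$ depending on $v$. This is enough for any fixed finite set of places. From now on $p$ is a prime at least $p_0$, where $p_0$ is large in terms of $\bfom$. In particular $p$ divides neither the norms of the $\omega_i$ nor the discriminant of $\bfom$. We show that there is no loss at all at such a prime, unless all the functions concentrate on $p\Z_p$.

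\begin{lemma}
\label{lem:good}
Let $U$ be $\Z_p$ or $\Z_p^\times$, and let $f_1,\dots,f_n$ be step functions with mean $1$ on $U$. If $U=\Z_p$, suppose that $\int_{p\Z_p}f_i<1/(4n)$ for some $i$. Then there exists $\bfa\in U^n$ such that
\begin{align*}
|\Phi(\bfa)|_p\prod_if_i(a_i)\geq|\Phi(\bfa)|_p\prod_if_i(a_i)^{\theta_0}\geq1.
\end{align*}
\end{lemma}

\begin{proof}
Since $|\Phi|_p\leq1$, the first inequality follows from the second. The set $U$ consists of $k\in\{p-1,p\}$ residue classes modulo $p$. Choose a class $r_i+p\Z_p$ on which the mean of $f_i$ is largest, and call this mean $H_i\geq1$. We may assume that $H=H_1$ is the least of the $H_i$.

Suppose first that $H\leq p/(4n)$. The polynomial $\Phi(t,r_2,\dots,r_n)$ has at most $n$ roots modulo $p$. Hence $f_1$ has mean at least $(k-nH)/(k-n)$ on some class of $U$ that is not a root. Choose $a_1$ in this class and $a_i\in r_i+p\Z_p$ for $i\geq2$, so that each function is at least its mean on the class. Then $|\Phi(\bfa)|_p=1$, and
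\begin{align*}
\prod_if_i(a_i)\geq\frac{H(k-nH)}{k-n}=1+\frac{(H-1)(k-n(H+1))}{k-n}\geq1.
\end{align*}

Suppose now that every $H_i$ exceeds $p/(4n)$. By hypothesis, $\bfr\not\equiv0\bmod p$. Let $\tau$ run over the embeddings $K\to\overline{\Q}_p$. The matrix $(\tau(\omega_i))$ has unit entries and unit determinant, so for some $\tau$ we have $|\tau(\bfa\cdot\bfom)|_p=1$ throughout $\bfr+p\Z_p^n$. Considering the other $n-1$ embeddings, we see that $G(\bft)=p^{n-1}|\Phi(\bfr+p\bft)|_p$ satisfies the hypothesis of Lemma~\ref{lem:crude} with $(n-1,\theta_0)$. Applying that lemma to the functions $f_i(r_i+pt)$ gives
\begin{align*}
\max_{\bfa}|\Phi(\bfa)|_p\prod_if_i(a_i)^{\theta_0}\gg_np^{1-n}\prod_iH_i^{\theta_0}\gg_np^{1/2},
\end{align*}
which suffices when $p_0$ is large.
\end{proof}

\begin{lemma}
\label{lem:higher}
If $n\geq3$, then~\eqref{eq:tensor} holds on $\Z_p$ with $G=|\Phi|_p$, $\theta=1$ and $c=1-O(p^{-2})$.
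\end{lemma}

\begin{proof}
We may assume that $\int f_i=1$ for all $i$, and that the supremum in~\eqref{eq:tensor} is less than $1$. Let $k\geq0$ be the largest integer such that $\mu_i=\int_{p^k\Z_p}f_i\geq1/(8n)$ for all $i$. Each $f_j$ is then at least $p^k/(8n)$ at some point $a_j\in p^k\Z_p$. If we replace one coordinate $a_i$ by an element $t$ of valuation $l<k$, then $|\Phi|_p=p^{-ln}$ at the resulting point. Hence $f_i(t)\leq p^{ln}(8n/p^k)^{n-1}$, and
\begin{align*}
1-\mu_i\ll\sum_{0\leq l<k}p^{(l-k)(n-1)}\ll p^{1-n}\leq p^{-2}.
\end{align*}
In particular $\mu_i\geq1/2$. By the maximality of $k$, the functions $t\mapsto f_i(p^kt)/(p^k\mu_i)$ satisfy the hypotheses of Lemma~\ref{lem:good}. As $\Phi$ is homogeneous of degree $n$, the supremum in~\eqref{eq:tensor} is at least $\mu_1\cdots\mu_n=1-O(p^{-2})$.
\end{proof}

When $n=2$ this argument loses $O(1/p)$ at each prime, which is too much. We then treat the common factors of $a_1$ and $a_2$ globally, by the following special case of the main theorem of~\cite{GW}.

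\begin{proposition}[Green--Walker]
\label{prop:GW}
Let $1\leq D\leq Y$, and let $B_1,B_2\subset[Y,2Y]$ be sets of integers such that $\gcd(b_1,b_2)\geq D$ for all $b_1\in B_1$ and $b_2\in B_2$. Then $|B_1||B_2|\ll Y^2/D^2$, with an absolute constant.
\end{proposition}

\begin{lemma}
\label{lem:quadratic}
Proposition~\ref{prop:local} holds when $n=2$ and $S$ consists of primes at least $p_0$.
\end{lemma}

\begin{proof}
Here $\theta_0=3/4$. Let $U=\prod_{p\in S}\Z_p^\times$, and for $a\in\Omega_S$ let $\psi_i(a)$ be the probability that $ua\in E_i$ when $u$ is uniform in $U$. Then
\begin{align*}
\mu(E_i)=\int\psi_i\,\mathrm{d}\mu=\int_0^1\mu(\psi_i\geq\tau)\,\mathrm{d}\tau .
\end{align*}
Since $\int_0^1\tau^{-3/4}\mathrm{d}\tau=4$, there exists $\tau_i\in(0,1]$ such that $E_i'=\{\psi_i\geq\tau_i\}$ has measure at least $\frac14\tau_i^{-3/4}\mu(E_i)$.

The sets $E_i$, and hence the sets $E_i'$, are unions of residue classes to some modulus. Let $Y$ be a large multiple of that modulus, and apply Proposition~\ref{prop:GW} to the integers of $[Y,2Y)$ that lie in $E_1'$ and in $E_2'$. We obtain positive integers $b_i\in E_i'$ with
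\begin{align}
\label{eq:gcd}
\gcd(b_1,b_2)^{-2}\gg\mu(E_1')\mu(E_2')\gg(\tau_1\tau_2)^{-3/4}\mu(E_1)\mu(E_2).
\end{align}

Let $p\in S$, let $p^k$ be the exact power of $p$ dividing $\gcd(b_1,b_2)$, and consider $G_p(\bfu)=|\Phi(u_1b_1,u_2b_2)|_p$ on $(\Z_p^\times)^2$. We claim that~\eqref{eq:tensor} holds on $\Z_p^\times$ for $G_p$, with $\theta=3/4$ and $c=p^{-2k}$. If $b_1$ and $b_2$ have different valuations, this is clear because $G_p$ is identically $p^{-2k}$. Otherwise $b_1/p^k$ and $b_2/p^k$ are units, and the claim follows from Lemma~\ref{lem:good} by a change of variables.

We tensorize over $p\in S$ and take $f_i(u)=1[ub_i\in E_i]$, which has mean $\psi_i(b_i)\geq\tau_i$. This gives a point of $E_1\times E_2$ at which $|\Phi|_S\geq\gcd(b_1,b_2)^{-2}(\tau_1\tau_2)^{3/4}$, and we conclude by~\eqref{eq:gcd}.
\end{proof}

\textit{Proof of Proposition~\ref{prop:local}.}
Write $S=S_0\sqcup S_1$, where $S_1$ consists of the primes of $S$ that are at least $p_0$. The proposition holds for $S_1$. This is Lemma~\ref{lem:quadratic} when $n=2$, and for $n\geq3$ it follows by tensorizing Lemma~\ref{lem:higher}, since $\prod_{p\geq p_0}(1-O(p^{-2}))\gg1$. For $a\in\Omega_{S_0}$, let $f_i(a)$ be the measure of the slice of $E_i$ above $a$. Applying the case of $S_1$ to these slices, we get
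\begin{align*}
\sup_{E_1\times\dotsb\times E_n}|\Phi|_S\gg\sup_{\bfa\in\Omega_{S_0}^n}|\Phi(\bfa)|_{S_0}\prod_if_i(a_i).
\end{align*}
By the remark after Lemma~\ref{lem:crude}, the right-hand side is at least $\prod_{v\in S_0}c_v\prod_i\mu(E_i)$. As $S_0$ is contained in a fixed finite set, the proof is complete.
\qed

\section{Large prime factors}
\label{sec:large}

It remains to combine the local inequality with the count of prime values.
\smallskip

\textit{Proof of Theorems~\ref{thm:squares} and~\ref{thm:norm}.}
We prove Theorem~\ref{thm:norm}. Theorem~\ref{thm:squares} is the case $K=\Q(i)$, $\bfom=(1,i)$. Put $\alpha_i=|A_i|/N$ and $\alpha=\alpha_1\cdots\alpha_n\geq\delta$. We choose $w\geq w_0$ and an integer $J$, both large in terms of $\delta$ and $\bfom$, and we set
\begin{align*}
q=W(w)^J,\qquad S=\{\infty\}\cup\{p:p<w\}.
\end{align*}

Partition $[N]$ into $Jq$ progressions, according to the class of $a$ modulo $q$ and the interval $(\frac{j-1}{J},\frac jJ]$ containing $a/N$. Each progression has $N/(Jq)+O(1)$ elements and corresponds to a cell of $\Omega_S$ of measure $1/(Jq)$. Let $E_i$ be the union of the cells whose progressions meet $A_i$ with relative density at least $\alpha_i/2$. These progressions contain at least $\alpha_iN/2$ integers, so $\mu(E_i)\geq\alpha_i/3$ when $N$ is large. By Proposition~\ref{prop:local}, there exist a constant $c_1=c_1(\bfom)>0$ and a point $\bfz\in E_1\times\dotsb\times E_n$ such that
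\begin{align}
\label{eq:point}
|\Phi(\bfz_\infty)|\geq c_1\alpha k,\qquad\text{where}\quad k=\prod_{p<w}|\Phi(\bfz_p)|_p^{-1}.
\end{align}
In particular $k\ll1/\delta$. Let $\calC=\calC_1\times\dotsb\times\calC_n$ be the product of the progressions whose cells contain the coordinates of $\bfz$.

Let $\bfa\in\calC$. We have $\Phi(\bfa/N)=\Phi(\bfz_\infty)+O(1/J)$, so for $J$ large~\eqref{eq:point} gives
\begin{align}
\label{eq:size}
|\Phi(\bfa)|\geq\tfrac12c_1\alpha kN^n.
\end{align}
For $J$ large we also have $kW(w)\mid q$. Since $\Phi(\bfa)\equiv\Phi(\bfz_p)\bmod p^J$ for $p<w$, the part of the ideal $(\bfa\cdot\bfom)$ lying above the primes $p<w$ has norm $k$. This part divides $q$, so it equals $\fk=(\bfa\cdot\bfom)+q\OK$, an ideal that does not depend on $\bfa\in\calC$. Consequently $\Lambda^{\fk}_w(\bfa\cdot\bfom)=1/(\kappa V(w))$ throughout $\calC$.

We now take $f_i=1_{A_i\cap\calC_i}$, and we apply Proposition~\ref{prop:cut} followed by Lemma~\ref{lem:compare} with $y=\exp((\log N)^{1/10})$. This gives
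\begin{align*}
\sum_{\bfa\in\calC}\Lambda^{\fk}(\bfa\cdot\bfom)\prod_i1_{A_i}(a_i)
\geq\frac{|\calC|}{\kappa V(w)}\big(2^{-n}\alpha-O(w^{-1/4})\big)-o(N^n).
\end{align*}
The $O$-constant depends only on $\bfom$, and the $o$-term is uniform in the sets, since there are only $O_\delta(1)$ possibilities for $\fk$. For $w$ large, the right-hand side is $\gg_\delta N^n$. By~\eqref{eq:logweight}, there are therefore $\gg_\delta N^n/\log N$ points $\bfa\in\calC\cap\prod_iA_i$ for which $(\bfa\cdot\bfom)\fk^{-1}$ is a prime ideal of degree one. At each of them $|\Phi(\bfa)|/k$ is a prime number, and by~\eqref{eq:size} it is at least $\frac12c_1|A_1|\cdots|A_n|$.
\qed

\appendix

\section{A bound for representations by quadratic forms}
\label{sec:rep}

For completeness we prove the standard estimate used in Lemma~\ref{lem:D}.

\begin{lemma}
\label{lem:rep}
Let $D$ be an integral quadratic form in $s$ variables of rank $r\geq2$, and let $L\geq1$. The number of $\bfz\in\Z^s\cap[-L,L]^s$ with $D(\bfz)=k$ is $O_D(L^{s-1})$ when $k=0$, and $O_{D,\eps}(L^{s-2+\eps})$ uniformly for $k\neq0$.
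\end{lemma}

\begin{proof}
The first bound holds for the zeros of any nonzero polynomial. For the second, we diagonalize over $\Q$ and clear denominators, which reduces us to $D=c_1z_1^2+\dotsb+c_rz_r^2$ with nonzero integers $c_i$. Fixing $z_3,\dots,z_s$ leaves an equation $c_1z_1^2+c_2z_2^2=k'$, in which we may assume that $k'\ll L^2$. When $k'\neq0$ it has $O(L^\eps)$ solutions of size $O(L)$, by the divisor bound in $\Z$ or in a quadratic field, where there are $O(\log 2L)$ units of height $L^{O(1)}$. When $k'=0$ it has $O(L)$ solutions. As $k\neq0$, this last case requires $r\geq3$, and it then occurs for only $O(L^{s-3})$ choices of $z_3,\dots,z_s$.
\end{proof}

\end{document}
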